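\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\cA}{\mathcal A}

\title{Embedding planar minors via treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a planar graph on $n$ vertices. We show that every graph of treewidth at least $n^{1+o(1)}$ has an $H$-minor. The exponent is best possible for every $H$. The previous general bound was $n^{6+o(1)}$, and an argument that first forces a square grid cannot give an exponent below $2$.
\end{abstract}

\section{Introduction}

An \emph{$H$-model} in a graph $G$ is a family of disjoint connected vertex sets, one for each vertex of $H$, in which adjacent vertices receive sets joined by an edge. These are the \emph{branch sets}, and $G$ has an \emph{$H$-minor} when such a model exists. Let $f(H)$ be the largest treewidth of a graph with no $H$-minor.

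Robertson and Seymour~\cite{RS5} proved in 1986 that $f(H)$ is finite exactly when $H$ is planar. The general bounds on $f(H)$ have been obtained through grids, since every planar graph on $n$ vertices is a minor of a grid of side $O(n)$~\cite{RST}. Robertson, Seymour and Thomas~\cite{RST} gave an exponential upper bound for the $k\times k$ grid, and the lower bound $\Omega(k^2\log k)$. Chekuri and Chuzhoy~\cite{CC} obtained the first polynomial bound. Its exponent was lowered to $19$ by Chuzhoy~\cite{Chuzhoy}, to $9$ by Chuzhoy and Tan~\cite{CT}, and recently to $6$ by Hajiaghayi~\cite{Haj}. Thus $f(H)\le n^{6+o(1)}$ for planar $H$ on $n$ vertices. This approach has a natural limit. A graph consisting of nested triangles, with consecutive triangles joined by matchings, needs a grid of side $\Omega(n)$, and forcing that grid requires treewidth $\Omega(n^2\log n)$.

Linear or nearly linear bounds are known for special graphs $H$, among them forests~\cite{BRST}, apex-forests~\cite{LS} and disjoint unions of cycles~\cite{JM}. They are also known for special hosts: a bounded-degree expander contains every graph of almost linear size as a minor~\cite{KR,CN}. Recent work has found dense minors under weaker hypotheses, namely a Cheeger condition~\cite{LXZ} and, in the work of Wang and Yang~\cite{WY}, a large crux. Large treewidth is weaker still, as \cite[Lemma~3.2]{WY} bounds the treewidth below by a constant times the crux. Planar grids show that it can force only planar minors. Our main theorem says that it forces all of them, up to almost the largest conceivable order.

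\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $c_\varepsilon$ such that every graph of treewidth at least $c_\varepsilon n^{1+\varepsilon}$ contains every planar graph on $n$ vertices as a minor.
\end{theorem}

The graph $K_{n-1}$ shows that $f(H)\ge n-2$ for every $H$ on $n$ vertices, so the exponent is tight. We do not determine the lower-order factor, and in particular we do not know whether it is polylogarithmic.

The proof assembles a large planar structure from smaller ones. The main obstacle is that the paths between two pieces arrive in an arbitrary order, and the Erd\H os--Szekeres theorem puts only a square root of them in order. Lemma~\ref{lem:sheets} orders almost all of them by letting paths travel back and forth between the pieces. It leaves a ``twist'' from a group of bounded order, which a maximum-cut argument later cancels.

Several tools come from earlier work. Partitions into well-linked clusters chosen by a potential function, and path-of-sets systems, are due to Chekuri and Chuzhoy~\cite{CCdec,CC}. Playing the rounds of the cut-matching game in disjoint subgraphs goes back to Rao and Zhou~\cite{RZ} and is central in~\cite{CT}. Lemma~\ref{lem:tie} is a form of the deletable edge lemma used in~\cite{Chuzhoy}, and Lemma~\ref{lem:root} follows the rooting arguments of~\cite{RS13,MSW}.

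\paragraph{Organization of the paper.}
Section~\ref{sec:notation} collects notation and standard tools. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:app} gives two applications. Four auxiliary lemmas are proved in the appendices.

\section{Notation}\label{sec:notation}

Contracted graphs keep their parallel edges. A graph may carry \emph{terminals}, which are half-edges with a single end. They count towards degrees, and a path may begin or end with one. When passing to a subgraph, we may regard edges leaving it as terminals. In a subcubic graph, edge-disjoint paths between terminals are disjoint. For $U\subseteq V(G)$, write $\overline U=V(G)\setminus U$, and let $\partial(U)$ be $e(U,\overline U)$ plus the number of terminals at $U$.

A \emph{$k$-wall} is the grid with $k$ rows and $2k$ columns from which the edges $(i,j)(i+1,j)$ with $i+j$ odd have been deleted. Its \emph{columns} are the $k$ disjoint zigzag paths from top to bottom. It is \emph{rooted} if it has a terminal at the top of each column. A $K_t$-model is \emph{rooted} if every branch set has a terminal.

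Throughout, $N$ is a sufficiently large upper bound on the number of vertices. We write $a\lesssim b$ if $a\le b(\log N)^{O(1)}$. We omit rounding of large numbers.

For $0<\alpha\le1$, a weight $\nu:V(G)\to\mathbb Z_{\ge0}$ is \emph{$\alpha$-well-linked} if
\[
e(U,\overline U)\ge\alpha\min\{\nu(U),\nu(\overline U)\}\qquad\text{for all }U\subseteq V(G).
\]
A set of vertices or terminals is identified with its counting weight. \emph{Well-linked} means $\frac12$-well-linked. We use the following standard facts.

\begin{enumerate}[label=\rm(F\arabic*),leftmargin=*]
\item\label{F:flow} Let $E_1,\dots,E_r$ be disjoint subsets of an $\alpha$-well-linked set of terminals in a subcubic graph. Let $a_i$ be integers with $|a_i|\le\alpha|E_i|$ and $\sum a_i=0$. By integrality of flows, there are disjoint paths from the sets with $a_i>0$ to those with $a_i<0$, exactly $|a_i|$ of which have an end in $E_i$.
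\item\label{F:group} An $\alpha$-well-linked set of terminals splits into groups of size at most $6/\alpha$ so that every set with at most one terminal in each group is well-linked~\cite[Section~2]{CC}. By Hall's theorem, such a set can contain $\lfloor\alpha|E_i|/6\rfloor$ terminals from each of any disjoint sets $E_i$.
\item\label{F:prune} Let $\nu$ be $\alpha$-well-linked and delete $z\le\alpha\nu(V(G))/16$ edges. Repeatedly removing the lighter side of a sparse cut leaves an induced subgraph which misses weight at most $4z/\alpha$ and in which $\nu$ is $\alpha/4$-well-linked.
\item\label{F:tw} If $\nu$ is $\alpha$-well-linked, and all degrees and all values of $\nu$ are at most $\Delta$, then the treewidth is $\Omega(\alpha\nu(V(G))/\Delta)-1$. Conversely, a graph of treewidth $k$ has a $1$-well-linked set of $\Omega(k)$ vertices~\cite{Reed}.
\item\label{F:line} Given $r$ disjoint sets of $y$ points on a line, a greedy sweep finds disjoint intervals containing $\lfloor y/r\rfloor$ points of the respective sets.
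\end{enumerate}

We also use K\H onig's theorem: a bipartite multigraph with $e$ edges and maximum degree $\Delta$ has a matching of size at least $e/\Delta$.

\begin{lemma}[\cite{CCsp}]\label{lem:sparsifier}
For large $k$, every graph of treewidth at least $k$ has a subcubic minor with at most $k^5$ vertices and treewidth at least $k/(\log k)^{O(1)}$.
\end{lemma}

\begin{lemma}[\cite{KRV}]\label{lem:KRV}
Let $V$ be a set of even size $k$. In each of $O(\log^2k)$ rounds, we name a bisection of $V$ and an adversary adds a perfect matching across it. We can play so that $V$ is well-linked in the union of the matchings.
\end{lemma}

\begin{lemma}\label{lem:linked}
Let $X$ be a graph on $k$ vertices with maximum degree $\Delta\lesssim1$ in which $V(X)$ is $\alpha$-well-linked, where $\alpha\gtrsim1$. Then $X$ has a set $Y$ of $\gtrsim k$ vertices such that any disjoint pairs from $Y$ can be joined by disjoint paths.
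\end{lemma}

\begin{proof}
By \cite[Theorem~1.1]{CN}, for an absolute constant $c$, every graph with at most $k(\alpha/\Delta)^c/(c\log k)$ vertices and edges is a minor of $X$. The Bene\v s network with $2^j$ inputs has $O(j2^j)$ edges, and joins its inputs to its outputs by disjoint paths according to any bijection. Add a perfect matching on its outputs, take a model in $X$, and choose one vertex in the branch set of each input.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $X$ be an ordered set of terminals of $G$, and place it in this order on the boundary of a closed topological disc. A \emph{picture on $X$} is a simple subcubic graph drawn there without crossings. It must have at most $|X|$ interior vertices, and may meet the boundary only in points of $X$, which are then vertices of degree one. We call $(G,X)$ a \emph{disc of size $|X|$} if $G$ contains a subdivision of every picture on $X$, with the path for the edge at $x\in X$ beginning with the terminal $x$. Let $\disc(G)$ be the largest size of such an $X$.

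A single terminal gives a disc. We still have a disc after discarding terminals, or after extending them by disjoint paths. We treat disjoint discs inside a larger graph as topological discs. Indeed, suppose that a simple subcubic graph is drawn with disjoint curves running through them and along other paths, and that no disc contains more vertices than its size. Then the drawing yields a subdivision. In particular, small regions next to disjoint intervals of $X$ behave as disjoint discs.

We prove the following rooted form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:disc}
Fix $0<\theta<1/2$ and let $N$ be large. If $G$ is a subcubic graph with at most $N$ vertices and $w\ge1$ well-linked terminals, then $\disc(G)\ge w^{1-\theta}N^{-2\theta}$.
\end{theorem}

\subsection{Putting paths in order}

Let $\pi$ be a permutation of $[y]$. Take two half-planes, the left and right \emph{sheets}, with $y$ points on the boundary of each. Join the $i$th point on the left to the $\pi(i)$th point on the right by a \emph{link}. The links are disjoint arcs outside the sheets. A \emph{route} is a family of disjoint curves that come from the far left, run through the sheets and along links, and leave to the far right. A curve may change sheets many times. The orders of the curves at their two ends define a permutation $\tau$, and we write $\tau\preceq\pi$.

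A \emph{product with $h$ factors} is a permutation of a lexicographically ordered set $[n_1]\times\dots\times[n_h]$ that reverses some coordinates and fixes the others. It is an involution, and it commutes with reversing the whole order.

\begin{lemma}\label{lem:sheets}
For every $\theta>0$ there are $h,c>0$ such that every permutation $\pi$ of $[y]$ admits a product $\tau\preceq\pi$ with at most $h$ factors and at least $cy^{1-\theta}$ points.
\end{lemma}

\begin{proof}
Here $N=y$ is large. A \emph{cell} is the set of links between a left interval and a right interval. Cells are \emph{independent} if their intervals are disjoint on both sides. Independent cells form a \emph{chain} if they appear in the same or in opposite orders on the two sides. We begin with three observations.

\begin{enumerate}[label=(\alph*),leftmargin=*]
\item A cell with $z\ge4s^2$ links contains a chain of $s$ cells with at least $z/(32s^4)$ links each. To see this, cut each side into $4s^2$ nearly equal intervals. Cells of the required size hold half of the links, so $s^2$ of them are independent by K\H onig's theorem. Now apply the Erd\H os--Szekeres theorem.
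\item Routes in the cells of a chain of odd length can be concatenated. We traverse the cells alternately rightwards and leftwards, and each U-turn reverses the order of the curves.
\item Suppose that independent cells are arranged according to a permutation $\sigma$, and that each admits the same product $\tau_1$. If $\tau_2\preceq\sigma$ is a product, then the lexicographic product of $\tau_2$ and $\tau_1$ is $\preceq\pi$. Indeed, replace each curve of the route for $\tau_2$ by parallel curves. These undergo $\tau_1$ an odd number of times and the reversal an even number of times.
\end{enumerate}

Let $\theta^*\le1/2$ be the infimum of the exponents for which the lemma holds, and suppose that $\theta^*>0$. Put
\[
C=\lceil18/\theta^*\rceil,\qquad \xi=\frac{\theta^*}{4C+34},\qquad q=y^\xi,\qquad p=q^C.
\]
Call $\pi$ \emph{flat} if, for some $a,b\ge1$ with $apb\ge y/q^{16}$, it has $a$ independent cells, each containing a chain of $p$ cells with at least $b$ links each, and all these chains have the same direction.

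Suppose that $\pi$ is flat. We use the lemma with $\theta=\theta^*+\xi/2$, making all factor sizes powers of two. Then only $\lesssim1$ products can occur in the $ap$ small cells. Hence $\gtrsim a$ of the large cells each contain $\gtrsim p$ small cells admitting one common product. Applying the lemma to the arrangement of these large cells, and using (c) twice, we get a product with boundedly many factors and size
\[
\gtrsim (ab)^{1-\theta}p\ge y^{1-\theta}p^\theta q^{-16}\ge y^{1-\theta}q^2 .
\]
We will show that if $\pi$ is not flat, then it admits the identity on $y^{1-\theta^*/2}$ points. Together these contradict the choice of $\theta^*$. So assume that $\pi$ is not flat.

\medskip\noindent\textbf{Claim 1.} \emph{A cell with $z\ge p^2q^{13}$ links either contains a chain of $p$ cells with at least $z/(pq^{13})$ links each, or is a \emph{sorter}. The latter means that any $z/(p^2q^{13})$ or fewer curves, divided into at most $q$ consecutive blocks, can be routed through it so that the blocks come out in any prescribed order or its reverse.}

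By (a), take a chain of about $q^2$ cells, odd in number, and inside each of them a chain of $2q+1$ cells with $\Omega(z/q^{12})$ links each. Consider one inner chain, say increasing, and let its middle cell have $z'$ links. Cut each side of the middle cell into $8p$ nearly equal intervals. The resulting cells with at least $z'/(128p^2)$ links hold half of its links. Suppose that two of them form a decreasing chain. Together with the other $2q$ cells of the inner chain, they let the blocks pass with any one adjacent transposition, or with none. If this happens for every inner chain, then (b) lets us perform a bubble sort.

Otherwise, in some middle cell, half of the links lie in at most $16p$ cells, no two of which form a decreasing chain. Those with at least $z'/(64p)$ links hold a quarter of the links. By K\H onig's theorem $p$ of them are independent, and they form a chain. This proves Claim~1.

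\medskip\noindent\textbf{Claim 2.} \emph{Let $u\le y/(p^2q^{16})$ curves be coloured with $R\lesssim1$ colours, forming $r$ monochromatic runs. They can be routed through any cell with $z=\Omega(y)$ links so that afterwards each colour is one run if $r\le q$, and there are at most $r/\sqrt q$ runs if $r>q$.}

If $r\le q$, use Claim~1, noting that its first outcome would make $\pi$ flat. Let $r>q$. Cut the runs into at most $2r$ blocks of at most $\lceil u/r\rceil$ curves. Put $B=\lfloor z/(20r)\rfloor$. Cut the left side of the cell into intervals with $B$ links, and the right side into intervals with $qB$ links. Call one of the resulting cells \emph{light} if it has fewer than $B/q$ links.

Suppose first that light cells hold half of the links. Then at least $2r$ left intervals have at least $B/4$ links in light cells. Colour the right intervals at random. By Chernoff's bound, we may assume that each of these left intervals has at least $B/(8R)$ links to each colour. Send the $i$th block through the $i$th such interval, along links to its own colour. The number of runs is then at most the number of right intervals, which is $O(r/q)$.

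Otherwise, K\H onig's theorem gives $z/(2qB)\ge10r/q$ independent cells with at least $B/q$ links each. If half of them had the first outcome of Claim~1, then $\pi$ would be flat. So half of them are sorters. Send $q$ consecutive blocks through each sorter and sort them by colour. This leaves $O(Rr/q)$ runs, and proves Claim~2.

\medskip
By (a), (b) and $O(1/\xi)$ applications of Claim~2, any sequence of $y/(p^2q^{16})$ curves with $R\lesssim1$ colours can be routed through $\pi$ so that each colour becomes one run. Take colours $0,1,\dots,R'$, where $R'=O(\log^2y)$, and draw $k\gtrsim y/(p^2q^{16})$ stars in the left sheet. Each star has one leg of each colour and one further leg to the far left. Route the coloured legs in this way, and continue those of colour $0$ to the far right.

For any bisection of the stars, the legs of colour $i$ can be matched across it by non-crossing arcs in the right sheet. So we may play round $i$ of Lemma~\ref{lem:KRV} with colour $i$. Let $Y$ be the set given by Lemma~\ref{lem:linked} for the resulting graph on the stars, and split it into halves $Y_1,Y_2$. Join the $i$th star of $Y_1$, in the order at the far left, to the $i$th star of $Y_2$, in the order at the far right. This is a route for the identity on at least $y/q^{2C+17}=y^{1-\theta^*/2}$ points.
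\end{proof}

\subsection{Auxiliary lemmas}

From now on $K=\lceil N^\epsilon\rceil$, where $\epsilon>0$ is fixed. The next two lemmas are deduced from Lemma~\ref{lem:sheets} in Appendix~\ref{app:assemble}. They combine many discs into one.

A \emph{crossbar of width $y$} in a subcubic graph $G$ consists of disjoint subgraphs, called \emph{leaves} and \emph{hubs}, and of disjoint paths internally disjoint from them. There are $y$ paths from each leaf to each hub, and $y$ paths from each leaf to terminals of $G$. In each hub, the ends of the paths must form a well-linked set of terminals. A \emph{$k$-wall of width $y$} consists of disjoint subgraphs, again called leaves, one for each vertex of a rooted $k$-wall. Each edge or terminal of the wall is represented by $y$ such paths. Either structure is \emph{ready} if every leaf is a disc whose terminals include the ends of its paths, or if $y=1$ and every leaf is connected.

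\begin{lemma}\label{lem:crossbar}
If $G$ contains a ready crossbar of width $y$ with $k$ leaves and at least $\frac12\log^4N$ hubs, then $\disc(G)\gtrsim ky/K^3$.
\end{lemma}

\begin{lemma}\label{lem:wall}
If $G$ contains a ready $k$-wall of width $y$, then $\disc(G)\gtrsim ky/K$.
\end{lemma}

The next two lemmas are proved in Appendix~\ref{app:root}. Given a weight $\nu$, a \emph{cluster of strength $x$} is a vertex set $C$ such that, for some $\delta$, the weight $\nu$ is $\delta$-well-linked in $G[C]$ and $\delta\nu(C)\ge x$.

\begin{lemma}\label{lem:split}
Let $G$ be subcubic, with an $\alpha$-well-linked weight $\nu\le3$ and a cluster of strength $x$. Let $E_1,\dots,E_r$, where $r\lesssim1$, be disjoint sets of at least $y$ terminals, all counted by $\nu$. Suppose that $\alpha\min\{x,y\}\ge N^{\Omega(1)}$. Then there are a vertex set $I$, a set $E$ of $\gtrsim x$ edges leaving $I$, and sets $E_j'\subseteq E_j$ of size $\gtrsim\alpha\min\{x,y\}$, such that $E$ is well-linked in $G[I]$ and $E\cup E_1'\cup\dots\cup E_r'$ is $\Omega(1)$-well-linked in $G-I$.
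\end{lemma}

\begin{lemma}\label{lem:thin}
There is an absolute constant $c$ with the following property. Let $J$ have maximum degree at most $\Delta$ and $w$ terminals that are $\Omega(1)$-well-linked, and let $t\ge5$. If $k=\lfloor w/(\Delta t\log N)^c\rfloor\ge1$, then $J$ contains a rooted $K_t$-model or a subdivision of a rooted $k$-wall.
\end{lemma}

\subsection{An extremal graph}

Fix $\theta$. Among the graphs in Theorem~\ref{thm:disc}, choose $G$, with $n$ vertices and a set $T$ of $w$ terminals, to minimize
\[
\rho=\disc(G)\,n^\theta/w^{1-\theta}.
\]
It suffices to show that $\rho>N^{-\theta}$, so suppose otherwise. Put $M=\disc(G)$ and $D(x)=M(x/w)^{1-\theta}$. By minimality, every subgraph $G'$ with $n'$ vertices and $x\ge1$ well-linked terminals satisfies
\begin{equation}\label{eq:min}
\disc(G')\ge D(x)(n/n')^\theta\ge D(x).
\end{equation}
Moreover,
\begin{equation}\label{eq:slack}
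D(x)\le xN^{-\theta}\quad\text{for }x\ge1,\qquad\text{and in particular }w\ge N^\theta .
\end{equation}
Below, the exponents in $K^{O(1)}$ depend only on $\theta$. We choose $\epsilon$ last, so that every such power that occurs is at most $N^{\theta/2}$. Put $R=\lceil\log^4N\rceil$ and $\delta=K^{-8}/6$.

Apply Lemma~\ref{lem:split} to $G$, and then to the graph that remains. We obtain disjoint induced subgraphs $I_1,I_2$ with well-linked sets of terminals $E_1,E_2$, and a set $T'\subseteq T$. These three sets have size $\gtrsim w$, and their union is $\Omega(1)$-well-linked in $O=G-I_1-I_2$. We may assume that $|E_1|=|E_2|=|T'|$. By \ref{F:flow}, we have $\disc(I_j)=O(M)$ for $j=1,2$.

A \emph{bundle} is a family of at least $w/K^{O(1)}$ disjoint paths. A \emph{router} is a subgraph with a $K^{-O(1)}$-well-linked weight $\nu\le3$ of total at most $wK^{O(1)}$, which counts the ends of all paths attached to it. A union of $K^{O(1)}$ routers, connected by bundles, is again a router. Indeed, a cut with few edges leaves almost all the weight of each router on one side, and the bundles force these sides to agree. For larger cuts, the bound on the total weight suffices.

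\begin{lemma}\label{lem:ready}
Consider a crossbar with $\lesssim1$ hubs, or a wall, of width at least $x/K^{O(1)}$ in $G$ or in $I_j$. Suppose that every leaf is a router containing a cluster of strength $x$. Then there is a ready structure of the same shape and of width $\gtrsim D(x)/K$.
\end{lemma}

\begin{proof}
If $D(x)<K$, keep one path from each family. Otherwise apply Lemma~\ref{lem:split} to each leaf in turn, with its families of paths as the sets $E_j$, and discard the paths that are not retained. Each family shrinks at most twice, so it keeps $x/K^{O(1)}$ paths. By \eqref{eq:slack}, this exceeds $D(x)$. By \eqref{eq:min}, the inner part of each leaf contains a disc of size $\gtrsim D(x)$. Treating the leaves in turn once more, use \ref{F:flow} in the outer part to join this disc to $\gtrsim D(x)$ of the remaining paths of each family.
\end{proof}

The next lemma is the key structural step. An expanding region made of small clusters yields a crossbar. If there is no such region, then few routers cover almost all of the graph.

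\begin{lemma}\label{lem:partition}
Let $I\in\{I_1,I_2\}$, let $K^3\le m,L\le K^{O(1)}$, and put $\mu=w/m$. Then one of the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item For some $x\le\mu/L$, the graph $I$ contains a crossbar of width at least $x/K^{50}$, with $R$ hubs and at least $\mu/(xK^{50})$ leaves. Its leaves and hubs are routers, and each leaf is a cluster of strength $\delta x$.
\item There are $K^{O(1)}$ disjoint routers in $I$, such that at most $\mu/(200L)$ edges and terminals join them to, or are terminals of, the rest of $I$. Each router $P$ contains a cluster $C$ of strength $\delta\partial(C)$, with $\mu/L<\partial(C)\le\mu$ and $\partial(P)\lesssim\partial(C)$. Every nonempty union $U$ of these routers has $\partial(U)\ge\mu/(2L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $I$ is connected. Let $g(x)=x(1+6\delta\ln x)$, whose increments on the integers up to $2\mu$ lie in $[1,2]$. Partition $V(I)$ into \emph{parts} $C$ with $\partial(C)\le\mu$, so as to minimize $\sum_C g(\partial(C))$. Let $\nu(u)$ count the terminals at $u$ and the edges at $u$ that leave its part. Thus $\nu(C)=\partial(C)$. Call $C$ \emph{small} if $\nu(C)\le\mu/L$, and \emph{large} otherwise. Put $\eta=6\delta(1+\ln\mu)$. For $1\le a\le b\le\mu$ we have
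\[
6\delta a\ln2\le g(a+b)-g(a)-g(b)\le\eta a .
\]
Comparing with the partitions obtained by splitting or merging parts gives the following.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The weight $\nu$ is $\delta$-well-linked in every part. Indeed, splitting along a cut with $e<\delta a$ edges and sides of weights $a\le b$ would change the sum by at most $4e-6\delta a\ln2<0$.
\item A union $U$ of parts with $\partial(U)\le\mu$ has $\nu(U)\le(1+\eta)\partial(U)$.
\item Two small parts $C,C'$ are joined by at most $\eta\min\{\nu(C),\nu(C')\}$ edges.
\end{enumerate}
Given a cut with $e$ edges, move every part to the side that holds most of its weight. By (a), this moves weight at most $e/\delta$ and leaves a cut with at most $e/\delta$ edges. Together with (b) and Menger's theorem, this gives:
\begin{enumerate}[label=(\alph*),leftmargin=*,resume]
\item A union $U$ of parts is reached by $\delta\min\{\mu,\nu(U)/2\}$ paths from the terminals that are disjoint outside $U$ and have distinct last edges. Also, if $\nu$ is $\phi$-well-linked in a subgraph of the contracted graph, then it is $\delta\phi/2$-well-linked in the union of the corresponding parts.
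\end{enumerate}

\emph{Case 1: some nonempty union $Z$ of small parts has at least $\nu(Z)/K$ edges joining different parts.}
Contract the parts of $Z$, and keep a bipartite subgraph with at least half of the edges. Put $\phi=1/(4K\log_2(3N))$, and repeatedly split components along cuts that violate $\phi$-well-linkedness. Charging to the lighter side shows that at most $\nu(Z)/(4K)$ edges are lost. So some piece $X$, in which $\nu$ is $\phi$-well-linked, has at least $\nu(X)/(4K)$ edges. By (b), $\nu(X)>\mu$. Let $A,A'$ be its vertex classes. Each has weight at least $\mu/(4K)$, so no vertex carries half of the weight of its class. In particular, $\deg_X(v)\ge\phi\nu(v)$ for all $v$.

We claim that if every vertex of $A'$ is kept independently with probability $p\gtrsim1$, then with high probability $\nu$ is $p\phi^3/24$-well-linked in what remains. For $z\in\mathbb R^A$ and $v\in A'$, put
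\[
V(z)=\min_{c}\sum_{u\in A}\nu(u)(z_u-c)^2,\qquad Q_v(z)=\min_c\sum_{u\in A}e(u,v)(z_u-c)^2 .
\]
Cheeger's inequality gives $\sum_vQ_v\ge\phi^2V/2$, and (c) gives $Q_v\le\eta V$. By the matrix Chernoff bound~\cite{Tropp}, the sum of $Q_v$ over the kept vertices is at least $p\phi^2V/4$, except with probability $N\exp(-p\phi^2/(16\eta))$. Consider a cut with $e$ edges, and a side $U$ with $\nu(U\cap A)\le\nu(A)/2$. Taking $z$ to be the indicator of $U\cap A$ gives $\nu(U\cap A)\le8e/(p\phi^2)$. Also $\phi\nu(U\cap A')\le e+\nu(U\cap A)$. The claim follows.

Give the vertices of $X$ independent uniform labels from $[R+2]$. Apply the claim to $A'$, and then to $A$ with $p\phi^3/24$ in place of $\phi$. This is legitimate because $\eta\lesssim K^{-8}$. By (d), $\nu$ is $\alpha$-well-linked in the union of the parts with any one label, where $\alpha\gtrsim K^{-17}$. By (c) and Chernoff's bound, we may also assume that every label has weight $\gtrsim\mu$, and that every $v\in X$ has $\gtrsim\nu(v)/K$ edges to every label.

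By (d), there are $\delta\mu/2$ paths from the terminals to $X$. Call the label that receives most of them the root label. From a second label choose, for a suitable $x$, parts with weights in $[x,2x)$, whose number is $\gtrsim\mu/x$ and at most $\mu/x$. These are the candidate leaves. The other $R$ labels are the hubs. Let each candidate offer $\lceil x/K^2\rceil$ edges to each other label. By \ref{F:flow} within the root label, $\gtrsim\mu/K^{25}$ of the paths from the terminals extend to edges offered by candidates.

Form a \emph{unit} from each such path and one edge from its candidate to each hub, using distinct edges for distinct units. Group the ends of these edges in each hub by \ref{F:group}. Greedily choose $\gtrsim\mu/K^{42}$ units so that no two meet the same group. Each candidate has at most $2x$ units, so at least $\mu/(xK^{50})$ candidates have at least $x/K^{50}$ chosen units. Restricting the weight in each hub to the ends of the chosen edges gives (i).

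\emph{Case 2: there is no such $Z$.}
We first bound the number $b$ of large parts. Let $C$ be large. By (d), (a) and \ref{F:group}, $G[C]$ has a well-linked set of $x\ge w/K^{O(1)}$ terminals that are joined by disjoint paths to terminals of $I$. Now \eqref{eq:min} gives $D(x)(n/|C|)^\theta=O(M)$. Hence $|C|\ge n/K^{O(1)}$, and $b\le K^{O(1)}$.

Let $Z_0$ be the union of the small parts. Counting edge ends gives $\nu(Z_0)\le2\nu(Z_0)/K+b\mu+w$, so $\nu(Z_0)\le wK^{O(1)}$. Let $Z_{j+1}$ consist of the parts $C\subseteq Z_j$ with at least $\nu(C)/6$ edges to other parts in $Z_j$. Then $\nu(Z_{j+1})\le12\nu(Z_j)/K$. So $\nu(Z_s)\le\mu/(200L)$ for some $s$ that is bounded in terms of $\theta$.

Start with each large part as a router, and absorb the parts of $Z_j\setminus Z_{j+1}$ in round $j=0,\dots,s-1$. As the terminals are well-linked, at most two thirds of the weight of a part $C$ comes from terminals. So a part $C$ absorbed in round $j$ has at least $\nu(C)/6$ edges to the current routers. At least $\nu(C)/12$ of these go to routers that receive at least $\nu(C)/(12b)$ of them. Let $C$ join the router at the end of a random such edge, independently of the other parts.

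A router $P$ absorbs expected weight at most $12\nu(P)$, in pieces of weight at most $\nu(P)$. By Chernoff's bound, we can arrange that all weights grow by a factor $O(\log N)$ in each round. Consider a cut of a final router that respects the parts and has $e$ edges. By induction on the rounds, the side without the large part has weight at most $(24b)^se$. By (d), the final sets are indeed routers. The last assertion of (ii) follows from (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
It is enough to find a disc of size $\gtrsim MK$ in $G$, $I_1$ or $I_2$.

\emph{Step 1: small leaves.} Suppose that outcome (i) of Lemma~\ref{lem:partition} holds. Lemmas~\ref{lem:ready} and~\ref{lem:crossbar} give a disc of size
\[
\gtrsim\frac{\mu}{xK^{50}}\cdot\frac{\delta D(x)}{K^4}\gtrsim\frac{M(w/x)^\theta}{mK^{62}} .
\]
So we may assume that in outcome (i) we always have
\begin{equation}\label{eq:wide}
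(w/x)^\theta\le mK^{63}.
\end{equation}

\emph{Step 2: routers in $I_1$.} Apply Lemma~\ref{lem:partition} to $I_1$ with $m_1=K^{13/\theta}$ and $L_1=(m_1K^{63})^{1/\theta}$. By \eqref{eq:wide}, outcome (ii) holds. Routers with at least $w/K^{O(1)}$ terminals each carry half of the terminals of $I_1$, and a router with cluster $C$ carries $\lesssim\partial(C)$ of them. By considering the dyadic ranges of $\partial(C)$, we find $x_1$ with $m_1\le w/x_1\le2m_1L_1$, and routers $Q_1,\dots,Q_k$ with $w/x_1\lesssim k\le w/x_1$. Each $Q_i$ contains a cluster of strength $\delta x_1$ and has a bundle of terminals in $E_1$.

\emph{Step 3: a wall or a biclique in $I_2$.} Put $t=\lceil3m_1L_1\rceil\ge k+1+R$. Apply Lemma~\ref{lem:partition} to $I_2$ with $L=tK^{50}$ and $m=L^{c'/\theta}$, where $c'$ is a large absolute constant. We claim that we either finish, or find the following.
\begin{enumerate}[label=$(\ast)$]
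\item\label{star} There are disjoint routers $P_0,\dots,P_k,H_1,\dots,H_R$ in $I_2$, with disjoint bundles from each $P_i$ to $E_2$ and to each $H_j$.
\end{enumerate}
In outcome (i) there are at least $t$ leaves, and $x\ge w/K^{O(1)}$ by \eqref{eq:wide}. So \ref{star} holds.

In outcome (ii), contract the routers and delete the rest. Delete also every class of parallel edges, and every set of terminals at one vertex, that is smaller than a suitable $w/K^{O(1)}$. In total we lose at most $\mu/(100L)$ edges and terminals. For the side $U$ of a cut that has fewer terminals, well-linkedness gave $e(U,\overline U)\ge\partial(U)/3\ge\mu/(6L)$ before these deletions. So now every cut has $e\ge\lambda:=\mu/(10L)$ edges, and has a side with at most $3e$ terminals.

Keep each edge and terminal independently with probability $c''\log N/\lambda$, where $c''$ is a large constant. There are at most $N^{2j}$ cuts with at most $j\lambda$ edges~\cite{KS}. So Chernoff's bound gives an outcome $J$ that has maximum degree $\lesssim L$ and at least $m$ terminals, which are $\Omega(1)$-well-linked. Every edge and terminal of $J$ represents a bundle, and every connected subgraph of $J$ represents a router.

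Apply Lemma~\ref{lem:thin} to $J$. A rooted $K_t$-model gives \ref{star}. Otherwise $I_2$ contains a wall of side at least $m/L^{3c}$ and width $w/K^{O(1)}$, whose leaves are routers containing clusters of strength $\delta\mu/L$. Lemmas~\ref{lem:ready} and~\ref{lem:wall} then give a disc of size
\[
\gtrsim\frac{m}{L^{3c}}\cdot\frac{D(\delta\mu/L)}{K^2}\ge\frac{Mm^\theta}{L^{3c+2}}\ge MK .
\]

\emph{Step 4: a crossbar in $G$.} Suppose that \ref{star} holds. Regard $T'$ and the terminal bundles of $Q_1,\dots,Q_k$ as $k+1$ sources, and the bundles from $P_0,\dots,P_k$ to $E_2$ as sinks. By \ref{F:flow} in $O$, there are disjoint paths with the same number $y\ge w/K^{O(1)}$ at every source and every sink. By Birkhoff's theorem, we can match the sources to the sinks so that each pair is joined by at least $y/(k+1)^2$ paths. After renumbering, there are bundles from $T'$ to $P_0$, and from $Q_i$ to $P_i$ for $1\le i\le k$.

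Merge $Q_i$ with $P_i$ for each $i\ge1$, and merge $P_0$ with $H_R$. Use \ref{F:flow} in the latter router to obtain a bundle from each $P_i$, $i\ge1$, to $T'$. Thin the bundles at $H_1,\dots,H_{R-1}$ by \ref{F:group}. This gives a crossbar in $G$ of width $w/K^{O(1)}$, whose $k$ leaves contain clusters of strength $\delta x_1$. By Lemmas~\ref{lem:ready} and~\ref{lem:crossbar},
\[
\disc(G)\gtrsim\frac{w}{x_1}\cdot\frac{\delta D(x_1)}{K^4}\gtrsim\frac{Mm_1^\theta}{K^{12}}=MK .
\]
This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a graph of large treewidth $k$, and take the subcubic minor $G_0$ given by Lemma~\ref{lem:sparsifier}. Take a well-linked set of vertices of $G_0$ as in \ref{F:tw}. Next to each of its vertices, subdivide an edge and attach a terminal. By \ref{F:group}, we obtain a subcubic graph with at most $N=2k^5$ vertices and $\gtrsim k$ well-linked terminals. By Theorem~\ref{thm:disc}, it has a disc of size at least $k^{1-12\theta}$. So $G_0$ contains a subdivision of every simple cubic planar graph with at most this many vertices.

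A planar graph on $n\ge4$ vertices is a minor of such a graph with at most $6n$ vertices: extend it to a triangulation and replace every vertex by a cycle. Taking $\theta$ small in terms of $\varepsilon$ proves the theorem.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Grids}

Since Theorem~\ref{thm:main} depends only on the number of vertices, it treats all shapes of grids alike.

\begin{corollary}
Treewidth $(ab)^{1+o(1)}$ forces the $a\times b$ grid and the cylinder $C_a\,\square\,P_b$ as minors.
\end{corollary}

For square grids this gives the exponent $2$, which matches the lower bound of~\cite{RST}. It also shows that the cubic growth conjectured in~\cite{DHK} does not occur.

\subsection{Packing and covering}

For fixed planar $H$, the Erd\H os--P\'osa function of $H$-models is $O_H(k\log k)$~\cite{CHJR}. The following bound has the optimal exponent in both $k$ and $|V(H)|$, since $K_{kn-1}$ requires $(k-1)n$ vertices.

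\begin{corollary}
For every $\varepsilon>0$ there is $c$ with the following property. If $H$ is a connected planar graph on $n$ vertices, then every graph has $k$ disjoint $H$-models or a set of at most $c(kn)^{1+\varepsilon}$ vertices meeting every $H$-model.
\end{corollary}

\begin{proof}
We prove by induction that $c(jn)^{1+\varepsilon}$ vertices suffice when the largest number of disjoint models is $j$. Let $j\ge1$. The graph excludes $j+1$ disjoint copies of $H$, so it has a tree-decomposition with bags of size $O_\varepsilon((jn)^{1+\varepsilon})$. For some bag $S$, each component left after deleting $S$ has at most $j/2$ disjoint models. These numbers sum to at most $j$. By induction, the components need at most $2^{-\varepsilon}c(jn)^{1+\varepsilon}$ vertices in total. Adding $S$ proves the bound if $c$ is large enough.
\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{lem:split} and~\ref{lem:thin}}\label{app:root}

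Two vertex sets are \emph{linked} if any two subsets of equal size, one from each, are joined by that many disjoint paths. A set is \emph{node-well-linked} if it is linked to itself.

A \emph{hairy system} of length $\ell$ and width $W$ consists of disjoint connected graphs $C_1,\dots,C_\ell,S_1,\dots,S_\ell$, disjoint $W$-sets $A_i,B_i,X_i\subseteq V(C_i)$, and $W$-sets $Y_i\subseteq V(S_i)$. In $C_i$, the sets $A_i$ and $B_i$ are node-well-linked, and $A_i$ is linked to $B_i$ and to $X_i$. In $S_i$, the set $Y_i$ is node-well-linked. The system also contains $W$ paths from $B_i$ to $A_{i+1}$ for each $i<\ell$, and $W$ paths from $X_i$ to $Y_i$ for each $i$. All these paths are disjoint, and internally disjoint from the graphs $C_j$ and $S_j$.

The set $\bigcup_iY_i$ is $1/(2\ell)$-well-linked in the system. Indeed, a cut with $e<W/3$ edges leaves all but $e$ vertices of every $A_i$ and every $Y_i$ on one common side, and larger cuts are trivial.

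\begin{lemma}[{\cite[Theorem~2.3]{CT}}]\label{lem:hairy}
There is a constant $c$ such that, for $\ell,W>1$, every graph of treewidth $k$ with $k/\log^ck>cW\ell^{48}$ contains a hairy system of length $\ell$ and width $W$.
\end{lemma}

\begin{lemma}[{\cite[Theorem~3.1]{CC}}]\label{lem:hub}
Let $A,B$ be disjoint linked $W$-sets in a connected graph, and let $g,t>1$ satisfy $(16g+10)t\le W$. Then the graph has a $g\times g$ grid minor, or it has $t$ disjoint paths from $A$ to $B$ such that any two are joined by a path internally disjoint from all $t$.
\end{lemma}

Given a $\beta$-well-linked vertex set $\Gamma$ with $|\Gamma|\ge2$, call a set \emph{major} if it contains more than half of $\Gamma$.

\begin{lemma}\label{lem:tie}
Let $G$ be edge-minimal subject to $\nu$ being $\alpha$-well-linked, and let $\Gamma$ be $\beta$-well-linked in $G$. Then every major set $U$ satisfies $e(U,\overline U)+\nu(U)\ge\beta|\Gamma|/4$.
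\end{lemma}

\begin{proof}
Write $e(U)=e(U,\overline U)$ and $d(U)=e(U)+\nu(U)$. Suppose that $U$ spans an edge. This edge lies in a cut $(X,Y)$ with $e(X)-1<\alpha\min\{\nu(X),\nu(Y)\}$. By well-linkedness and integrality, $e(U\cup X)\ge e(X)-\nu(U\cap Y)$. Submodularity now gives $d(U\cap X)\le d(U)$, and likewise $d(U\cap Y)\le d(U)$. If $U$ spans no edge, then every split of $U$ has this property.

Thus a minimal counterexample $U$ splits into two proper subsets, each with $d<\beta|\Gamma|/4$. Neither is major, so each contains fewer than $|\Gamma|/4$ vertices of $\Gamma$. This contradicts the fact that $U$ is major.
\end{proof}

\begin{lemma}\label{lem:root}
Let $\Gamma$ be $\beta$-well-linked in a subgraph $F$ of $G$, and let $q\le\beta|\Gamma|/10$ be a multiple of $r$. Let $E_1,\dots,E_r$ be disjoint sets of terminals such that every major $U$ with $e(U,\overline U)\le q$ has at least $q$ terminals from each $E_j$. Let $Z_1,\dots,Z_\ell\subseteq V(F)$ be disjoint, each containing more than $2q/\beta$ vertices of $\Gamma$. Then for some $i$ there is $Z\subseteq Z_i$ with the following properties.
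\begin{enumerate}[label=\rm(\roman*)]
\item The set $Z_i\setminus Z$ contains at most $q/\beta$ vertices of $\Gamma$, and is joined to $Z$ by at most $q/\ell$ edges of $F$.
\item There are at least $q-q/\ell$ edge-disjoint paths from terminals to $Z$, at most $q/r$ from each $E_j$. Each avoids $Z$ until its last edge, which is an edge of $F$ coming from outside $Z_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a set $S$ of at most $q$ terminals \emph{free} if, counting only the terminals in $S$, every major $U$ has $\partial(U)\ge|S|$. Call a major set \emph{tight} if equality holds, as it does for $V(G)$. A tight set misses at most $q/\beta\le|\Gamma|/10$ vertices of $\Gamma$. So by submodularity, the intersection of two tight sets is tight, and there is a least tight set. Adding a terminal at this set keeps $S$ free. By hypothesis, we can therefore build a free set $S$ with $q/r$ terminals from each $E_j$.

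Delete the other terminals, and delete edges outside $F$ for as long as $S$ remains free. Let $U$ be the least tight set in the resulting graph. Every remaining edge outside $F$ leaves some tight set, so all edges inside $U$ belong to $F$. Choose $i$ such that at most $q/\ell$ of the $q$ edges and terminals counted by $\partial(U)$ are incident with $Z=Z_i\cap U$. Then (i) holds.

The set $Z$ contains more than $q/\beta$ vertices of $\Gamma$, so any superset of $Z$ with $\partial<q$ would be major, which is impossible. By Menger's theorem, there are $q$ edge-disjoint paths from $S$ to $Z$, which we stop when they reach $Z$. Each enters $U$ exactly once and then stays in $U$. Discard those that enter $U$ at $Z$. The others satisfy (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Take an edge-minimal spanning subgraph of the cluster in which $\nu$ is still $\delta$-well-linked. By \ref{F:tw} and Lemma~\ref{lem:hairy}, it contains a hairy system $F$ of length $\ell=4r$ and width $W\gtrsim x$. Put $\Gamma=\bigcup_iY_i$ and $\beta=1/(2\ell)$. Let $q$ be the largest multiple of $r$ that is at most $\alpha\min\{y,W/\ell\}/20$.

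If $U$ is major and $e(U,\overline U)\le q$, then $\nu(U)\ge W/16$ by Lemma~\ref{lem:tie}. Hence $\nu(\overline U)\le q/\alpha\le y/2$. So Lemma~\ref{lem:root} applies, with $Z_i$ consisting of $C_i$, $S_i$ and the paths between them. It gives $i$ and $Z$, and at least $3q/(4r)$ paths from each $E_j$, all ending in $A_i\cup B_i$. Let $E_j'$ be the set of terminals of $E_j$ that they use.

By (i), \ref{F:prune} and \ref{F:group}, there is $I\subseteq V(S_i)\cap Z$ such that the last edges of $\Omega(W)$ of the paths from $X_i$ to $Y_i$ form a well-linked set $E$ in $G[I]$. The graph $G-I$ contains $C_i$, in which $A_i\cup B_i\cup X_i$ is $\Omega(1)$-well-linked. It also contains paths from $E\cup\bigcup_jE_j'$ to this set, and these use each edge at most twice. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
We may assume that $J$ is edge-minimal subject to the well-linkedness of its terminals. By Lemma~\ref{lem:tie}, the hypothesis of Lemma~\ref{lem:root} on terminals then holds, with $r=1$, whenever $q\le\beta|\Gamma|/10$. Take a hairy system of length $(2\Delta t+1)t^2$ and width $W\ge w/(\Delta t\log N)^{O(1)}$. Apply Lemma~\ref{lem:hub} to each $C_i$ with $g=\lfloor W/(26t)\rfloor$.

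Suppose that no grid occurs. Divide the system into $\ell=2\Delta t+1$ blocks, each with $t^2$ consecutive graphs $C_i$, and apply Lemma~\ref{lem:root} to these blocks with $q=2\Delta t$. As $q<\ell$ and the blocks are connected, $Z$ is a whole block, and all $q$ paths enter it at its two ends. Half of them enter at the same end. By Menger's theorem, we obtain $t$ disjoint paths from terminals to that end. Continue them through the block, using the graphs $C_i$ alternately to link up, and to supply $t$ paths with a connection between one prescribed pair. This gives a rooted $K_t$-model.

Otherwise, $J$ contains a subdivided $g'$-wall $F$, where $g'=\lfloor g/2\rfloor$. Let $\Gamma$ contain one vertex of each column. It is $1$-well-linked: a cut with fewer than $g'$ edges misses some row, and so cuts every column that has a vertex on the other side. Apply Lemma~\ref{lem:root} with $q=\lfloor g'/100\rfloor$ to eight disjoint vertical strips of nearly equal width.

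In the chosen strip, at most $q/8$ row segments and at most $q/8$ columns meet both $Z$ and its complement. At least $q$ columns lie in $Z$, and hence so do all the other row segments. At least $7q/16$ paths enter the strip from the same side, along distinct rows. So at least $q/4$ of them enter along row segments that lie in $Z$. By Menger's theorem, $q/(4\Delta)$ of these row segments are joined to terminals by disjoint paths outside $Z$. Together with the columns in $Z$, they form a grid minor of side $\lfloor q/(4\Delta)\rfloor$ with terminals along one side. This contains the required rooted wall.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:crossbar} and~\ref{lem:wall}}\label{app:assemble}

Fix $y\le3N$, and take $h,c$ from Lemma~\ref{lem:sheets} with $\theta=\epsilon/4$. Put $B=\lceil N^{\epsilon/(3h)}\rceil$, and shorten each factor of a product to a power of $B$. This gives $b=O(1)$, depending on $y$ but not on the permutation, such that $\sigma:=B^b\ge y/K$ and every permutation of $[y]$ admits an element of the group $\cA$ of the $2^b$ products on $[B]^b$. We allow $b=0$.

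Orient all discs. Suppose that two of them are joined by $y$ paths, whose ends lie in an interval of each that contains no ends of other paths in use. Using small regions next to these intervals as sheets, we obtain a \emph{ribbon} $e$ of $\sigma$ disjoint curves. Number their ends clockwise in one disc and anticlockwise in the other. The curves then induce a \emph{twist} $\tau(e)\in\cA$, which does not depend on the direction of $e$. The ribbon is \emph{flat} if $\tau(e)=1$. When one ribbon is continued into another by parallel curves across a disc, the twists multiply. A \emph{root ribbon} consists of $\sigma$ paths to terminals of $G$. We may give it any twist, because we choose the order of these terminals.

Given a graph whose edges are ribbons, choose a map $p$ from its vertices to $\cA$ that maximizes the number of \emph{good} edges, those $uv$ with $\tau(uv)=p(u)p(v)$. Multiplying $p$ by $a\in\cA$ on one side of a cut makes each edge of the cut good for exactly one $a$, and affects no other edge. Hence
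\begin{equation}\label{eq:good}
\text{at least a $1/|\cA|$ fraction of the edges of every cut are good.}
\end{equation}
A path of good edges between vertices with the same value of $p$ is a flat ribbon.

When $y=1$, all twists are trivial. Each leaf will then carry just one path or one vertex, so it only needs to be connected.

\begin{lemma}\label{lem:compose}
Suppose that $G$ has $k$ root ribbons, where $k$ is large, and that every picture $F$ on these $k$ roots in which each edge has an interior end can be realized as follows. Its interior vertices are distinct discs of size at least $\sigma$, and its edges are disjoint flat ribbons, which leave each disc in the cyclic order given by $F$. Then $\disc(G)=\Omega(k\sigma)$.
\end{lemma}

\begin{proof}
If $\sigma<9$, use one curve in each ribbon. Otherwise put $s=\lfloor\sigma/3\rfloor$, and take a block of $s$ terminals from each of the first $k'$ roots, where $k'$ is a small constant multiple of $k$. Let $H$ be a picture on these $k's$ terminals. By subdividing and adding edges, we may assume that every edge has an interior end and that the interior vertices induce a connected subcubic graph of order $O(k's)$.

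Cut a spanning tree of this graph into $O(k')$ subtrees with at most $s$ vertices each. Contract each subtree, and shrink each block to a point. Repeatedly delete loops that bound an empty face, and merge parallel edges that bound an empty face. By Euler's formula, $O(k')$ edges remain. Replace each vertex by a path of vertices of degree at most three, with the subtree or block at one end, and subdivide edges where necessary. This gives a picture $F$ with $O(k')\le k$ interior vertices.

The graph $H$ is drawn in a thickening of $F$, with at most $s$ vertices at each vertex of $F$ and at most $3s\le\sigma$ curves along each edge. The realization of $F$ is such a thickening, so $G$ contains the required subdivision of $H$.
\end{proof}

In both proofs below, we may assume that $k$ exceeds any fixed power of $\log N$, since otherwise a single leaf and its paths to the terminals suffice.

\begin{proof}[Proof of Lemma~\ref{lem:wall}]
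If $y\le K$, reduce the width to $1$. Otherwise use \ref{F:line} to separate the families at each leaf, losing a constant factor. Turn the families into ribbons, and choose $p$ as above. The terminals of the wall are $1$-well-linked, so by \eqref{eq:good} they are $\Omega(1)$-well-linked in the subgraph of good edges. This subgraph is planar. By Lemma~\ref{lem:thin} with $t=5$, it contains a subdivided rooted $k_1$-wall with $k_1\gtrsim k$.

Consider the branch vertices of its middle row that have an edge going up. A set $S$ of $\Omega(k_1)$ of them have the same value $p_0$ of $p$, and have orientations that all agree, or all disagree, with the standard drawing of this wall. After reversing all orientations if necessary, they agree. Order the terminals of the root ribbon at a vertex $v$ so that its twist is $p(v)p_0$. By Lemma~\ref{lem:compose}, it remains to draw in the wall any picture $F$ on the first $k_2$ roots, with its interior vertices in $S$ and with the given cyclic orders. Here $k_2$ is a small constant multiple of $k_1$.

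Add edges to connect $F$, and follow the contour of a spanning tree of its interior. This gives an arc across the picture that has all roots on one side, passes through every interior vertex, and crosses $F$ only $O(k_2)$ times. Straighten it to a horizontal line with the roots on top. After $O(1)$ further crossings near each interior vertex, we may assume that its edges leave it upwards, or to the left or right along the line.

Assign the vertices, and the points where edges meet or leave the line, to distinct columns in the same order, with the vertices placed in $S$. The pieces of edges on either side of the line do not cross. So they can be drawn along these columns and distinct rows, with inner pieces nearer the middle row. Finally, use the top third of the rows to lead the root edges to their roots.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crossbar}]
We keep $\lfloor\log^4N\rfloor$ hubs at most, and we allow leaves to be regions of discs and paths to run through discs. The hubs and the terminal set of $G$ are called \emph{directions}. If $y\le K^2$, reduce the width to $1$. Otherwise use \ref{F:line} to make the paths for different directions end in disjoint intervals of each leaf. This costs a polylogarithmic factor, and we keep writing $y$ for the width.

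\emph{The matching step.} Let $A,A'$ be disjoint sets of leaves with $|A|=|A'|\gtrsim k$, and take an unused hub. By \ref{F:flow}, it gives at least $|A|y/3$ disjoint paths from $A$ to $A'$. Call a pair of leaves \emph{heavy} if it is joined by at least $y/K^2$ of them. If half of the paths join heavy pairs, then K\H onig's theorem gives a matching of at least $|A|/6$ heavy pairs, and we say that the step \emph{succeeds}.

Suppose that it fails, so that $y>K^2$. In each leaf of $A$, cut the $y$ terminals for this hub into $K$ nearly equal intervals. Then $\Omega(|A|K)$ intervals have at least $y/(20K)$ paths in pairs that are not heavy. Assign to each leaf of $A'$ a random direction other than this hub. Each leaf of $A'$ receives fewer than $y/K^2$ of these paths from any one interval. So by Chernoff's bound, we may assume that each of these intervals has $\gtrsim y/K$ paths to leaves of every direction.

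Inside each leaf of $A'$, continue the incoming paths by nested curves into its paths for the assigned direction. The regions next to the intervals are now the leaves of a new ready crossbar, with one hub fewer. It has $\gtrsim kK$ leaves, and its width is $\gtrsim y/K$ and at most $y/K$. We discard everything else and start again with this crossbar. This can happen only $O(1/\epsilon)$ times. So we may assume that every matching step succeeds.

\emph{Building an expander.} Set aside half of the leaves as \emph{hosts}, and play the game of Lemma~\ref{lem:KRV} on the others. In each round, repeat the matching step on the unmatched leaves until at most $k/\log^3N$ remain, and match these by fictitious edges. This uses $O(\log^3N)$ hubs and $o(k)$ fictitious edges. By \ref{F:prune}, the real edges contain a graph of maximum degree $O(\log^2N)$ on $\Omega(k)$ leaves, whose vertex set is $\Omega(1)$-well-linked.

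Keep $\lceil y/K^2\rceil$ paths for each edge, and turn them into a ribbon of width $\sigma\ge y/K^3$. Choose $p$ as above. By \eqref{eq:good} and Lemma~\ref{lem:linked}, there is a set $Y$ of $\gtrsim k$ leaves in which any disjoint pairs can be joined by disjoint paths of good edges.

\emph{Attaching the hosts.} Split $Y$ into equal parts $Y_0,\dots,Y_{3|\cA|}$. Starting with $|Y_0|$ hosts, apply the matching step between the remaining hosts and a subset of $Y_j$ for $j=1,\dots,3|\cA|$, keeping only the matched hosts. We obtain $\gtrsim k$ hosts, each with $3|\cA|$ ribbons, and all these ribbons end at distinct leaves of $Y\setminus Y_0$.

Label a ribbon $e$ from a host to $v\in Y$ by $\tau(e)p(v)$. Every host has three ribbons with the same label, and $\gtrsim k$ hosts have three ribbons with one common label $p_0$. At each $v\in Y_0$ take a root ribbon, with its terminals ordered so that its twist is $p(v)p_0$.

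Now let $F$ be a picture on a fixed set of $\gtrsim k$ of these roots, no more numerous than the remaining hosts. Place its interior vertices at hosts, and assign the edges at each vertex to the three chosen ribbons in the correct cyclic order. Each edge of $F$ determines a pair in $Y$, and these pairs are disjoint. Joining them by disjoint paths of good edges realizes $F$ with flat ribbons. By Lemma~\ref{lem:compose}, $\disc(G)\gtrsim k\sigma\ge ky/K^3$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BRST} D.~Bienstock, N.~Robertson, P.~Seymour and R.~Thomas, Quickly excluding a forest, \emph{J. Combin. Theory Ser. B} 52 (1991).

\bibitem{CHJR} W.~Cames van Batenburg, T.~Huynh, G.~Joret and J.-F.~Raymond, A tight Erd\H os--P\'osa function for planar minors, \emph{Adv. Comb.} (2019).

\bibitem{CCdec} C.~Chekuri and J.~Chuzhoy, Large-treewidth graph decompositions and applications, \emph{Proc. STOC} (2013).

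\bibitem{CCsp} C.~Chekuri and J.~Chuzhoy, Degree-3 treewidth sparsifiers, \emph{Proc. SODA} (2015).

\bibitem{CC} C.~Chekuri and J.~Chuzhoy, Polynomial bounds for the grid-minor theorem, \emph{J. ACM} 63 (2016).

\bibitem{Chuzhoy} J.~Chuzhoy, Improved bounds for the excluded grid theorem, arXiv:1602.02629.

\bibitem{CN} J.~Chuzhoy and R.~Nimavat, Large minors in expanders, arXiv:1901.09349.

\bibitem{CT} J.~Chuzhoy and Z.~Tan, Towards tight(er) bounds for the excluded grid theorem, \emph{J. Combin. Theory Ser. B} 146 (2021).

\bibitem{DHK} E.~Demaine, M.~Hajiaghayi and K.~Kawarabayashi, Algorithmic graph minor theory: improved grid minor bounds and Wagner's contraction, \emph{Algorithmica} 54 (2009).

\bibitem{Haj} M.~Hajiaghayi, A polynomial-time sixth-power excluded grid theorem, arXiv:2611.16755.

\bibitem{JM} G.~Joret and P.~Micek, Note on the treewidth of graphs excluding a disjoint union of cycles as a minor, arXiv:2602.05844.

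\bibitem{KS} D.~Karger and C.~Stein, A new approach to the minimum cut problem, \emph{J. ACM} 43 (1996).

\bibitem{KRV} R.~Khandekar, S.~Rao and U.~Vazirani, Graph partitioning using single commodity flows, \emph{J. ACM} 56 (2009).

\bibitem{KR} J.~Kleinberg and R.~Rubinfeld, Short paths in expander graphs, \emph{Proc. FOCS} (1996).

\bibitem{LS} A.~Leaf and P.~Seymour, Tree-width and planar minors, \emph{J. Combin. Theory Ser. B} 111 (2015).

\bibitem{LXZ} C.~Li, L.~Xu and B.~Zhou, Large complete minors from a Cheeger condition, arXiv:2609.15414.

\bibitem{MSW} D.~Marx, P.~Seymour and P.~Wollan, Rooted grid minors, \emph{J. Combin. Theory Ser. B} 122 (2017).

\bibitem{RZ} S.~Rao and S.~Zhou, Edge disjoint paths in moderately connected graphs, \emph{SIAM J. Comput.} 39 (2010).

\bibitem{Reed} B.~Reed, Tree width and tangles: a new connectivity measure and some applications, \emph{Surveys in Combinatorics} (1997).

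\bibitem{RS5} N.~Robertson and P.~Seymour, Graph minors. V. Excluding a planar graph, \emph{J. Combin. Theory Ser. B} 41 (1986).

\bibitem{RS13} N.~Robertson and P.~Seymour, Graph minors. XIII. The disjoint paths problem, \emph{J. Combin. Theory Ser. B} 63 (1995).

\bibitem{RST} N.~Robertson, P.~Seymour and R.~Thomas, Quickly excluding a planar graph, \emph{J. Combin. Theory Ser. B} 62 (1994).

\bibitem{Tropp} J.~Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012).

\bibitem{WY} X.~Wang and D.~Yang, Embedding dense minors via crux, arXiv:2610.39957.

\end{thebibliography}

\end{document}
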